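# Clearing a Market Needs More Than Modest Interaction

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how many rounds of interaction a market needs to reach an efficient allocation when goods are substitutes. We use the model of Dobzinski, Nisan, and Oren, in which bidders with private valuations over $m$ items broadcast polynomial-size messages in rounds. Their protocol and Assadi's lower bound show that $\widetilde\Theta(\log m)$ rounds are necessary and sufficient for a polylogarithmic approximation with subadditive bidders. For gross substitutes, polynomial communication suffices even for exact efficiency. It is natural to expect that polylogarithmically many rounds suffice as well.

We show that they do not, even for two bidders whose valuations are independent and have all marginal values in $\{0,1\}$. With two matroid rank bidders, every polynomial-communication protocol for an efficient allocation needs $2^{\Omega((\log m)^{1/3})}$ rounds. Below this threshold, $r$ rounds cannot approximate the gains from trade over a public endowment within a factor of $m^{\Omega(1/\log^2(r+1))}$. The same round lower bound holds for two-party unweighted matroid intersection, and for two-party submodular minimization with polynomial range. We also show that $k$ goods in exponential supply require $\Omega(k/\log k)$ rounds, which for computing the optimal welfare is tight up to $O(\log^2 k)$. The main proof builds pointer chasing out of submodular gates, using a recursion that doubles the number of rounds at each level.

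## 1 Introduction

A combinatorial auction divides a set $M$ of $m$ items among bidders. Each bidder $i$ has a private valuation $v_i:2^M\to\mathbb R_+$. An allocation is *efficient* if it maximizes the social welfare, the sum of the bidders' values for their bundles. Nobody knows all the valuations, so the bidders have to communicate.

Dobzinski, Nisan, and Oren [10] asked how much of this communication must be sequential. In each round of their model, all bidders write on a shared blackboard at once, and the total communication must be polynomial. They proved that $O(\log m)$ rounds give a polylogarithmic approximation for subadditive bidders. Assadi [2] proved that this requires $\Omega(\log m/\log\log m)$ rounds. Approximate efficiency therefore takes only a modest amount of interaction.

The classical theory of markets promises more than approximation. If goods are gross substitutes, a Walrasian equilibrium exists [15], and its allocation is exactly efficient. Such an allocation can be found with polynomial communication [17]. The known procedures, however, use polynomially many rounds. This leads to the following question.

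> *When goods are substitutes, can a market be cleared in polylogarithmically many rounds of polynomial communication?*

The hard valuations of [2] are not submodular, and that paper asks for bounded-round lower bounds for submodular bidders. Dobzinski, Ron, and Vondrák [11] gave one for matroid rank bidders, but only for a single round. Multi-round lower bounds are known for value queries [5, 8, 9] and for graph problems [1, 3, 7, 12]. In all of these the hard inputs have polynomial-size descriptions, so a bidder in our model could broadcast the whole input in the first round.

### 1.1 Our Results and Techniques

We answer the question negatively for matroid rank valuations. These are the submodular valuations whose marginal values are all $0$ or $1$, and they are gross substitutes. Our lower bound also applies to approximation. Given a public initial allocation, the *gains from trade* are the amount by which the optimal welfare exceeds the welfare of that allocation.

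> **Main Result.** There is a constant $c>0$ such that the following holds for all large $m$ and all $1\le r\le 2^{c(\log m)^{1/3}}$. For two bidders with independent matroid rank valuations, no $r$-round protocol with polynomial communication approximates the gains from trade within a factor of $m^{c/\log^2(r+1)}$. In particular, an efficient allocation requires $2^{\Omega((\log m)^{1/3})}$ rounds.

The protocol may be randomized and the bidders may have unlimited computational power. The communication lower bound that we prove is $\exp(m^{\Omega(1/\log(r+1))})$.

The result separates exact from approximate efficiency. No price adjustment process, nor any other polynomial-communication protocol, reaches a $(1-\varepsilon)$ fraction of the optimal welfare in $\mathrm{polylog}(m/\varepsilon)$ rounds. To our knowledge, no published lower bound ruled this out for gross substitutes. We do not determine the true number of rounds: augmenting paths give an upper bound of $O(m)$, and a large gap remains.

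As a warm up, we obtain a nearly tight bound for goods in large supply. With $k$ goods and $2^{O(k)}$ copies of each, polynomial communication requires $\Omega(k/\log k)$ rounds, while $O(k\log k)$ rounds suffice to compute the optimal welfare.

**Gates.** By the matroid union theorem, maximizing welfare is dual to minimizing a sum $F_A+F_B$ of submodular functions, one held by each bidder. We make this minimization simulate pointer chasing. The ground set is divided into layers, and a pointer is represented by a subset of a layer. A *gate* is a submodular function on two layers. It charges a set that contains a pointer in the first layer but omits the next pointer in the second. One gate encodes a superpolynomially large table.

A direct chain of such gates quickly becomes too large. In the warm up, each gate must outweigh all later ones, so the number of items is exponential in the length of the chain. One can avoid this by representing pointers as sparse sets, using ideas from the matroids of Balcan and Harvey [4]. But then each gate makes the pointers denser by a fixed factor, so the first layer must be exponentially large. With $m$ items, neither chain goes beyond $O(\log m)$ steps.

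**Flooding.** Our main idea is a gate that makes pointers sparse again. It sends the current pointer, in sparse form, to many parallel copies of the remaining computation. It also *floods* a small fraction of the copies, chosen according to the pointer, by forcing their entire input layers into the set. The flooded copies supply the density that the gate needs to be submodular. They compute nothing useful, but they do not affect the other copies, and there are so few of them that discarding them at the end is cheap.

This lets us run a hard instance twice in series, with both runs starting from the same density. The recursive constructions of [1, 2] gain one round per level, whereas ours doubles the number of rounds. After $d$ levels it simulates $2^d$ pointer jumps with $2^{O(d^3)}$ items. The lower bound then follows from the known hardness of pointer chasing.

### 1.2 Other Related Work

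For unit-demand bidders with short messages, Alon, Nisan, Raz, and Weinstein [1] and Braverman and Oshman [7] proved round lower bounds for approximate efficiency. Guruswami and Onak [12] proved superlinear communication bounds for perfect matching with few rounds. Assadi, Chen, and Khanna [3] used a form of pointer chasing to prove nearly quadratic bounds for weighted cuts and submodular minimization with few rounds. Blikstad, Mukhopadhyay, Nanongkai, and Tu [6] proved an $\Omega(m\log m)$ deterministic communication bound for matroid intersection. All of these communication bounds are polynomial.

In the value query model, Balkanski and Singer [5] proved a nearly logarithmic round lower bound for submodular minimization. Chakrabarty, Chen, and Khanna [8] proved a bound of $\widetilde\Omega(m^{1/3})$, which also holds for matroid intersection. Chakrabarty, Graur, Jiang, and Sidford [9] proved $\Omega(m/\log m)$ for functions of exponential range. Our warm up is a communication version of their theorem, and it borrows their use of layers with geometrically decreasing weights.

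On the algorithmic side, auction algorithms approximate matroid intersection within $1-\varepsilon$ in $\mathrm{poly}(1/\varepsilon,\log m)$ bidding rounds; see [13, 20] for recent results.

## 2 Preliminaries

**Notation.** We write $[a]=\{1,\dots,a\}$, and $\log$ has base $2$. If the elements of a set $S$ have weights, $w(S)$ is their total weight. A set function $f$ is *submodular* if $f(S)+f(S')\ge f(S\cup S')+f(S\cap S')$ for all $S,S'$. Equivalently, every second difference $f(S+u+v)-f(S+u)-f(S+v)+f(S)$, with distinct $u,v\notin S$, is nonpositive. A function defined on part of a ground set is extended by ignoring the other elements.

**Concentration bounds.** We use the following standard form of the Chernoff bound.

**Proposition 2.1.** *If $X$ is a sum of independent $[0,1]$-valued random variables and $\mathbb E X\le\mu$, then $\Pr(X\ge2\mu)\le e^{-\mu/3}$.*

**Layers and codewords.** Fix a number $s$ of rows. The *layer* with alphabet size $a$ is the set $L_a=[s]\times[a]$. Each of its nodes has weight $1/s$, so $w(L_a)=a$. A *codeword* is a subset with exactly one node in each row. It has weight $1$ and occupies a $1/a$ fraction of the layer.

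**Lemma 2.2.** *Let $D,A,b$ be positive integers with $A\ge12D$ and $e^D\ge2A$. Put $s=bA^3$ and $N=2^b$. For every integer $2\le a\le A$ there are codewords $H_1,\dots,H_N\subseteq L_a$ such that:*

1. *$w(H_\lambda\cap H_\mu)\le2/a$ whenever $\lambda\ne\mu$;*
2. *for every $J\subseteq[N]$ with $|J|=Da$, the union $\bigcup_{\lambda\in J}H_\lambda$ misses at most a $1/A$ fraction of $L_a$.*

*Proof.* Choose the node of each codeword in each row independently and uniformly.

Two codewords agree in $s/a$ rows in expectation. By Proposition 2.1 and a union bound, the first property fails with probability at most $N^2e^{-s/(3a)}\le e^{2b-bA^2/3}<1/2$.

Now fix $J$. The missed fractions of the different rows are independent, and each has mean $(1-1/a)^{Da}\le e^{-D}\le1/(2A)$. Their average therefore exceeds $1/A$ with probability at most $e^{-s/(6A)}=e^{-bA^2/6}$. There are at most $e^{bDA}\le e^{bA^2/12}$ choices of $J$, so the second property also fails with probability less than $1/2$. ∎

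### 2.1 Combinatorial Auctions

All our instances have two bidders, Alice and Bob, with valuations $v_A$ and $v_B$. The lower bounds extend to more bidders by adding bidders who value nothing. A *matroid rank valuation* is a submodular function $v$ with $v(\emptyset)=0$ and all marginal values in $\{0,1\}$. The optimal welfare is
$$\mathsf{sw}=\max_{S\subseteq M}\ \big(v_A(S)+v_B(M\setminus S)\big).$$
Given a public endowment $(E,M\setminus E)$, the gains from trade are
$$\mathsf{gft}=\mathsf{sw}-v_A(E)-v_B(M\setminus E).$$

Items are grouped into *goods*, and both bidders treat the copies of a good as interchangeable. In our instances, the endowment gives each bidder half the copies of each good.

### 2.2 Communication Model

In each round, both bidders simultaneously write a message on a blackboard. A message may depend on the bidder's valuation, on earlier rounds, and on public or private randomness. The output is determined by the blackboard and the public randomness. The cost of a protocol is the worst-case total number of bits written. Protocols must succeed with probability at least $2/3$.

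**Approximation guarantee.** A protocol *$\alpha$-approximates the gains from trade* if it outputs a number in $[\mathsf{gft}/\alpha,\mathsf{gft}]$. In the allocation version, it must instead output an allocation whose welfare exceeds that of the endowment by at least $\mathsf{gft}/\alpha$. Our lower bounds cover both versions. One extra round, in which the bidders announce their values, turns an allocation into a number.

**Pointer chasing.** In the problem $\mathrm{PC}_{N,T}$, Alice and Bob hold independent uniformly random maps $\varphi_A,\varphi_B:[N]\to[N]$. Write $\varphi_t=\varphi_A$ for odd $t$ and $\varphi_t=\varphi_B$ for even $t$. Let $p_0=1$ and $p_t=\varphi_t(p_{t-1})$. The goal is to output $p_T\bmod2$. We use the following bound of Mao, Yang, and Zhang, which improves on [18, 21].

**Proposition 2.3 ([16]).** *A deterministic protocol with at most $T-1$ alternating messages, starting with Alice, that solves $\mathrm{PC}_{N,T}$ with probability at least $2/3$ communicates $\Omega(N/T)$ bits.*

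**Corollary 2.4.** *A randomized blackboard protocol that solves $\mathrm{PC}_{N,T}$ in at most $T-2$ rounds has cost $\Omega(N/T)$.*

*Proof.* Fix the randomness by averaging. Then simulate $r$ rounds with $r+1$ alternating messages. Alice sends her message for round 1, Bob sends his for rounds 1 and 2, Alice sends hers for rounds 2 and 3, and so on. ∎

### 2.3 Tools from Submodular Optimization

**Fact 2.5 (Matroid union theorem; see [19, Chapter 42]).** *For matroid rank valuations,*
$$\mathsf{sw}=\min_{R\subseteq M}\ \big(v_A(R)+v_B(R)+|M\setminus R|\big).$$

The next lemma uses the standard construction of a matroid from an integer submodular function.

**Lemma 2.6.** *Let $F_A,F_B:2^V\to\mathbb Z$ be submodular, and let $C$ be a positive integer with $\max F_i-\min F_i\le C$ for $i\in\{A,B\}$. Consider a market with goods $V$ and $2C$ copies of each good. There are matroid rank valuations $v_A,v_B$, with $v_i$ determined by $F_i$ and $C$, such that*
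$$\mathsf{sw}=2C|V|-F_A(\emptyset)-F_B(\emptyset)+\min(F_A+F_B),$$
$$\mathsf{gft}=\min(F_A+F_B)-\min F_A-\min F_B.$$

*Proof.* The function $G_i(U)=F_i(U)-F_i(\emptyset)+C|U|$ is monotone and submodular, and $G_i(\emptyset)=0$. Let $M(U)$ be the set of all copies of the goods in $U$, and define
$$v_i(S)=\min_{U\subseteq V}\ \big(G_i(U)+|S\setminus M(U)|\big).$$
The expression being minimized is submodular in the pair $(S,U)$, so $v_i$ is submodular. It vanishes at $\emptyset$ and has marginal values in $\{0,1\}$. Hence it is a matroid rank valuation.

Substitute these valuations into Fact 2.5 and minimize over $R$ first. This gives
$$\mathsf{sw}=\min_{U,U'\subseteq V}\ \big(G_A(U)+G_B(U')+2C\,|V\setminus(U\cap U')|\big).$$
By monotonicity we may take $U=U'$, which gives the first formula. Bidder $i$ has value $C|V|-F_i(\emptyset)+\min F_i$ for $C$ copies of each good. This gives the second formula. ∎

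## 3 Warm Up: A Lower Bound for Goods in Large Supply

In this section, size is measured by the number $k$ of goods, and supplies are written in binary.

**Theorem 1.** *There is a constant $c>0$ such that the following holds for all large $k$ and all $1\le r\le ck/\log k$. Consider two matroid rank bidders and $k$ goods with $2^{O(k)}$ copies each. Every $r$-round protocol that computes the optimal welfare, or an efficient allocation, has cost $2^{\Omega(k/r)}$. Hence $\mathrm{poly}(k)$ communication requires $\Omega(k/\log k)$ rounds.*

For computing the optimal welfare, this is tight up to $O(\log^2k)$. The smallest minimizer $R$ in Fact 2.5 is unique, so it is invariant under permuting the copies of a good. Thus $\mathsf{sw}$ is the minimum of a submodular function on the $k$ goods, and the bidders can evaluate that function on polynomially many sets in one round. Jiang's algorithm [14] minimizes it in $O(k\log k)$ such rounds, as noted in [9].

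### 3.1 A Hard Input Distribution for Large Supply

Let $T=r+3$ and $h=2\lfloor k/(2T+2)\rfloor$, so that $h\ge2$. Let $N=\binom h{h/2}$ and $\Lambda=8h^3$.

> **Distribution $\mathcal D_{\mathrm{large}}$.**
>
> 1. Let $V$ consist of $T+1$ disjoint copies $V_0,\dots,V_T$ of $[h]$. For $S\subseteq V$, view $S_t=S\cap V_t$ as a subset of $[h]$, and put $S_{T+1}=\emptyset$. List the $(h/2)$-subsets of $[h]$ as $P_1,\dots,P_N$.
> 2. Draw an instance of $\mathrm{PC}_{N,T}$. Let $\psi_t(P_\lambda)=P_{\varphi_t(\lambda)}$ and $\beta(P_\lambda)=\lambda\bmod2$. On all other subsets of $[h]$, let $\psi_t=\emptyset$ and $\beta=0$.
> 3. Let $u_t(S)=|S_t\,\triangle\,\psi_t(S_{t-1})|$ for $1\le t\le T$, and let $u_{T+1}(S)=\beta(S_T)$. Define $f_0(S)=|S_0\triangle P_1|$ and, for $1\le t\le T+1$,
> $$f_t(S)=u_t(S)+h\,\big(h/2-|S_{t-1}|\big)\big(|S_{t-1}|+|S_t|\big).$$
> 4. Let $F=\sum_{t=0}^{T+1}\Lambda^{T+1-t}f_t$. Let $F_B$ consist of the terms with even $t\in[2,T]$, and let $F_A$ consist of the other terms.
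> 5. Output the market of Lemma 2.6 with $C=\Lambda^{T+2}$, padded to $k$ goods with worthless goods.

We have $|f_t|\le2h^3$ for all $t$. So $C$ is large enough for Lemma 2.6, and $\log C=O(T\log h)=O(k)$. Each $F_i$ depends only on $\varphi_i$, and $F_i(\emptyset)$ does not depend on the input. It remains to check submodularity.

**Claim 3.1.** *Every $f_t$ is submodular.*

*Proof.* The function $f_0$ is modular. For $t\ge1$, consider a second difference in two elements.

- If both lie in $V_{t-1}$, then $u_t$ contributes at most $2h$ and the product term contributes $-2h$.
- If one lies in $V_{t-1}$ and the other in $V_t$, then $u_t$ contributes at most $2$ and the product term contributes $-h\le-2$.
- In all other cases, both contributions are zero. ∎

### 3.2 The Lower Bound for Distribution $\mathcal D_{\mathrm{large}}$

**Lemma 3.2.** $\min F=p_T\bmod2$.

*Proof.* Suppose $S_t=P_{p_t}$ for all $t\le T$. Then $f_0,\dots,f_T$ vanish at $S$, and $F(S)=p_T\bmod2$.

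Otherwise, let $t$ be the first index with $S_t\ne P_{p_t}$. The terms before $f_t$ vanish. Also $f_t(S)\ge1$, because either $t=0$ or $|S_{t-1}|=h/2$. Therefore
$$F(S)\ \ge\ \Lambda^{T+1-t}\Big(1-\frac{2h^3}{\Lambda-1}\Big)\ \ge\ \frac\Lambda2\ >\ 1.\qquad∎$$

*Proof of Theorem 1.* By Lemmas 2.6 and 3.2, $\mathsf{sw}$ equals a public constant plus $p_T\bmod2$. Given an efficient allocation, the bidders can reveal $\mathsf{sw}\bmod2$ in one more round by sending the parities of their values. In either case we solve $\mathrm{PC}_{N,T}$ in $r+1=T-2$ rounds, with at most two extra bits.

Since $N\ge2^{h/2}$, Corollary 2.4 gives a cost of $\Omega(2^{h/2}/T)-2$. This is $2^{\Omega(k/r)}$ when $c$ is small enough. ∎

In terms of the number $m$ of individual items, this argument gives at most $O(\log m)$ rounds. The next section goes beyond that limit.

## 4 Main Result: A Lower Bound for Matroid Rank Bidders

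**Theorem 2.** *Let $r\ge1$ and $d=\lceil\log(r+3)\rceil$, and suppose that $\log m\ge240\,d^2(d+10)$. There is a product distribution over pairs of matroid rank valuations on $m$ items, with a fixed endowment, on which every $r$-round protocol that approximates the gains from trade within*
$$\alpha=m^{1/(240d^2)}$$
*has cost $\exp\big(\Omega(m^{1/(240d)})\big)$.*

We first construct the gates, then assemble them into the hard distribution, and finally prove the lower bound.

### 4.1 Submodular Gates

A gate has input nodes $X$ and output nodes $Y$. Each label $\lambda\in[N]$ has an input set $I_\lambda\subseteq X$ and an output set $O_\lambda\subseteq Y$. For $J\subseteq[N]$, write $I(J)$ and $O(J)$ for the corresponding unions.

We want $I_\lambda\cup O_\lambda$ to be cheap, while a set that contains $I_\lambda$ and omits much of $O_\lambda$ is expensive. The next lemma achieves this when the input sets are nearly disjoint and any $K$ output sets nearly cover $Y$. The device of minimizing over small subfamilies, correcting for their overlaps, and truncating comes from Balcan and Harvey [4]. We add the output side, and we use its covering property to justify the truncation.

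**Lemma 4.1.** *Let $X,Y$ be disjoint finite sets with positive weights. Let $\delta>0$, and let $K$ be a positive integer. Suppose that*

- *(G1) $w(I_\lambda\cap I_\mu)\le\delta/(2K)$ whenever $\lambda\ne\mu$;*
- *(G2) $w(Y\setminus O(J))\le\delta K/2$ whenever $|J|=K$.*

*Then there is a submodular function $f$ on $X\cup Y$, whose values are integer combinations of $\delta$ and the weights, such that:*

- *(a) $f(\emptyset)=0$, and $0\le f(S)\le w(Y\setminus S)$ for all $S$;*
- *(b) $f(I_\lambda\cup O_\lambda)\le\delta$ for all $\lambda$;*
- *(c) if $Z\subseteq O_\lambda$ and $w(Z)\ge w(I_\lambda)$, then $f(S)\ge w(S\cap I_\lambda)-w(S\cap Z)$ for all $S$.*

*Proof.* For $J\subseteq[N]$, define
$$\Phi(S,J)=w\big((S\cap X)\cup I(J)\big)+w\big(O(J)\setminus S\big)+\sum_{\lambda\in J}\big(\delta-w(I_\lambda)\big).$$
Introduce a further symbol $\top$, with $\Phi(S,\top)=w(Y\setminus S)$ and the conventions $J\cup\top=\top$ and $J\cap\top=J$. Call $J$ *admissible* if $J=\top$ or $|J|\le K$. Define
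$$f(S)=\min_{J\text{ admissible}}\Phi(S,J).$$

If $|J|\le2K$, then (G1) gives
$$\sum_{\lambda\in J}w(I_\lambda)-w(I(J))\le\binom{|J|}2\frac\delta{2K}\le\frac{\delta|J|}2.$$
Consequently, for $|J|\le2K$,
$$\Phi(S,J)\ \ge\ w\big((S\cap X)\setminus I(J)\big)+w\big(O(J)\setminus S\big)+\frac{\delta|J|}2.\tag{1}$$

*Properties (a) and (b).* Nonnegativity follows from (1). The three upper bounds follow by taking $J=\emptyset$, $J=\top$, and $J=\{\lambda\}$, respectively.

*Property (c).* Let $J$ be admissible. If $J=\top$ or $\lambda\in J$, then
$$\Phi(S,J)\ge w(Z\setminus S)\ge w(I_\lambda)-w(S\cap Z).$$
Otherwise, (G1) gives $w(I_\lambda\cap I(J))\le\delta|J|/2$. Then (1) gives $\Phi(S,J)\ge w(S\cap I_\lambda)$. Both cases imply (c).

*Submodularity.* We first show that, for all $J,J'$,
$$\Phi(S,J)+\Phi(S',J')\ \ge\ \Phi(S\cup S',J\cup J')+\Phi(S\cap S',J\cap J').\tag{2}$$

Suppose that neither $J$ nor $J'$ is $\top$. The sets $(S\cap X)\cup I(J)$ and $(S'\cap X)\cup I(J')$ have union $((S\cup S')\cap X)\cup I(J\cup J')$. Their intersection contains $(S\cap S'\cap X)\cup I(J\cap J')$. So the first term of $\Phi$ satisfies (2). The second term equals $w((S\cap Y)\cup O(J))-w(S\cap Y)$, and satisfies (2) for the same reason. The third term is modular in $J$.

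Now suppose that $J=\top$, with $J'$ arbitrary. Then
$$\Phi(S,\top)-\Phi(S\cup S',\top)=w\big(Y\cap(S'\setminus S)\big)\ \ge\ \Phi(S\cap S',J')-\Phi(S',J').$$
The inequality holds because deleting an input node never increases $\Phi$, and deleting an output node increases it by at most that node's weight. This proves (2).

Let $J$ and $J'$ attain $f(S)$ and $f(S')$. Then $J\cap J'$ is admissible, so the last term of (2) is at least $f(S\cap S')$. Put $S''=S\cup S'$ and $J''=J\cup J'$. If $J''$ is admissible, then $\Phi(S'',J'')\ge f(S'')$. If not, then $K<|J''|\le2K$, and (1) and (G2) give
$$\Phi(S'',J'')\ \ge\ w\big(O(J'')\setminus S''\big)+\frac{\delta K}2\ \ge\ w(Y\setminus S'')\ \ge\ f(S'').$$
In both cases, (2) shows that $f(S)+f(S')\ge f(S\cup S')+f(S\cap S')$. ∎

By (a), a gate costs nothing on a set that contains all its nodes.

### 4.2 A Hard Input Distribution for $r$-Round Protocols

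Fix $d\ge2$ and a power of two $D\ge2^{d+10}$. Set
$$\delta=1/D,\qquad A=D^{4d+6},\qquad b=D^d,\qquad N=2^b,\qquad s=bA^3.$$
For $0\le j\le d$, let $a_j=D^{4(d-j)+3}$. For $0\le j<d$, let $g_j=a_j/D^3$ and $q_j=sg_j$. Thus
$$a_0=A/D^3,\qquad a_{j+1}=a_j/D^4=g_j/D,\qquad a_d=D^3.$$

We have $A\ge12D$ and $\ln(2A)\le(4d+7)\ln D\le4\log D\cdot\ln D\le D$. So Lemma 2.2 applies. We fix its codewords for every alphabet size, independently of the bidders' inputs. We write $H_\lambda(L)$ for the codeword of label $\lambda$ in a layer $L$.

We use two kinds of gates.

**Step gates.** The input is a layer $X=L_a$, with $I_\lambda=H_\lambda(X)$. The output is any weighted set $Y$ whose total weight is an integer $a'\le a/D^3$. The sets $O_\lambda\subseteq Y$ are arbitrary. Take $K=2Da'$.

- (G1) holds because $\delta/(2K)=1/(4D^2a')\ge D/(4a)\ge2/a$.
- (G2) holds because $w(Y)=\delta K/2$.

When $Y$ is a layer and $O_\lambda=H_{\varphi(\lambda)}(Y)$, we call this the *step gate for the map $\varphi$*.

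**Flood gates.** At level $j<d$, the input is a layer $X=L_{a_j}$, with $I_\lambda=H_\lambda(X)$. The output $Y$ consists of $q_j$ disjoint copies $Y_z$ of $L_A$, indexed by the nodes $z$ of $L_{g_j}$. For this gate, the weights in $Y$ are divided by $q_j$, so that $w(Y)=A$.

We say that $\lambda$ *floods* $z$ if $z\in H_\lambda(L_{g_j})$. Each label floods a $1/g_j$ fraction of the indices. Define
$$O_\lambda\cap Y_z=\begin{cases}Y_z&\text{if $\lambda$ floods $z$,}\\ H_\lambda(Y_z)&\text{otherwise.}\end{cases}$$
Take $K=Dg_j$.

- (G1) holds because $\delta/(2K)=D/(2a_j)\ge2/a_j$.
- By Lemma 2.2, any $K$ labels together flood all but a $1/A$ fraction of the indices. They leave weight at most $1\le g_j/2=\delta K/2$ uncovered, so (G2) holds.

A step gate applies an arbitrary map and shrinks the alphabet. A flood gate restores the alphabet size to $A$ in every unflooded copy.

We now combine these gates into *blocks*. A block of level $j$ has an input layer $L_A$, an output layer $L_{a_j}$, and a cost function that is a positive combination of gates. It applies $2^j$ maps in sequence.

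> **Block $\mathcal B_j(\varphi_1,\dots,\varphi_{2^j})$.**
>
> The block $\mathcal B_0(\varphi)$ is the step gate for $\varphi$ from $L_A$ to $L_{a_0}$. For $j<d$, a block of level $j+1$ is built on fresh nodes as follows.
>
> 1. Take one level-$j$ block for the first $2^j$ maps, called the *head*. Its input layer is the input layer of the new block.
> 2. For each $z\in L_{g_j}$, take a level-$j$ block for the last $2^j$ maps, called *tail $z$*.
> 3. Add a flood gate from the output layer of the head to the input layers of the tails.
> 4. Add a new output layer $L_{a_{j+1}}$. For each $z$, add a step gate for the identity map from the output layer of tail $z$ to this common layer. Call it *exit $z$*.
> 5. Define the cost as
> $$\text{head}\ +\ \text{flood gate}\ +\ \frac1{q_j}\sum_z\big(\text{tail }z+\text{exit }z\big).$$

The nodes of a block do not depend on the maps. Only the level-$0$ gates do, and each of them depends on a single map.

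The next lemma says that a block behaves like a single gate for the composed map.

**Lemma 4.2.** *Consider $\mathcal B_j(\varphi_1,\dots,\varphi_{2^j})$, with input layer $X$, output layer $Y$, and cost function $B$. Let $\lambda\in[N]$, and let $\nu=(\varphi_{2^j}\circ\dots\circ\varphi_1)(\lambda)$.*

1. *There is a set $S$ with $S\cap X=H_\lambda(X)$, $S\cap Y=H_\nu(Y)$, and $B(S)\le(4\cdot2^j-3)\delta$.*
2. *Every set $S$ satisfies $B(S)\ge w(S\cap H_\lambda(X))-w(S\cap H_\nu(Y))$.*

*Proof.* For $j=0$, these are properties (b) and (c) of Lemma 4.1. Assume the lemma at level $j$, and put $e_j=(4\cdot2^j-3)\delta$. Consider a block of level $j+1$, and let $\mu$ be the image of $\lambda$ under the maps of the head. The maps of each tail then take $\mu$ to $\nu$.

*Part 1.* Choose $S$ as follows.

- In the head, take the set given by induction for $\lambda$.
- In each tail not flooded by $\mu$, take the set given by induction for $\mu$.
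- In each tail flooded by $\mu$, take all the nodes.
- In the new output layer, take $H_\nu(Y)$.

The head costs at most $e_j$. The flood gate sees exactly $I_\mu\cup O_\mu$, so it costs at most $\delta$. An unflooded tail and its exit together cost at most $e_j+\delta$. A flooded tail costs $0$, and its exit costs at most $w(Y)=a_{j+1}$ by (a). A $1/g_j$ fraction of the tails is flooded, so
$$B(S)\ \le\ e_j+\delta+(e_j+\delta)+\frac{a_{j+1}}{g_j}\ =\ 2e_j+3\delta\ =\ e_{j+1}.$$

*Part 2.* Let $Y'$ be the output layer of the head. Let $X_z$ and $X'_z$ be the input and output layers of tail $z$. Using the ordinary layer weights $1/s$, define
$$x_0=w(S\cap H_\lambda(X)),\qquad x_1=w(S\cap H_\mu(Y')),\qquad x_4=w(S\cap H_\nu(Y)),$$
$$x_2=\frac1{q_j}\sum_zw(S\cap H_\mu(X_z)),\qquad x_3=\frac1{q_j}\sum_zw(S\cap H_\nu(X'_z)).$$

By induction, the head costs at least $x_0-x_1$.

For the flood gate, let $Z=\bigcup_zH_\mu(X_z)$, where the union includes the flooded tails. This set lies in $O_\mu$ and has weight $1$ in that gate. By (c), the flood gate costs at least $x_1-x_2$.

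The average cost of the tails is at least $x_2-x_3$ by induction. The average cost of the exits is at least $x_3-x_4$ by (c). Adding the four bounds gives $B(S)\ge x_0-x_4$. ∎

We can now define the hard distribution. Put $T=2^d$ and $Q=s\prod_{j<d}q_j$.

> **Distribution $\mathcal D_d$.**
>
> 1. Draw an instance of $\mathrm{PC}_{N,T}$. Build $\mathcal B_d(\varphi_1,\dots,\varphi_T)$, with input layer $X$, output layer $Y$, and cost function $B$.
> 2. Add a node $\tau$ of weight $1$. Add a step gate $f$ from $Y$ to $\{\tau\}$, with $O_\lambda=\{\tau\}$ for odd $\lambda$ and $O_\lambda=\emptyset$ for even $\lambda$.
> 3. On the set $V$ of all nodes, define
> $$F(S)=Q\cdot\Big(w\big(H_1(X)\setminus S\big)+B(S)+f(S)+\mathbf 1[\tau\in S]\Big).$$
> 4. Let $F_B$ consist of the last term and the level-$0$ gates for $\varphi_B$, with their coefficients in $F$. Let $F_A$ consist of all the other terms.
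> 5. Output the market of Lemma 2.6 with $C=QDA$.

**Claim 4.3.** *The functions $F_A$ and $F_B$ are submodular and take values in $\{0,\dots,C\}$. The market has at most $D^{116d^2}$ items.*

*Proof.* Each function is a positive combination of gates and nonnegative modular terms. So it is submodular and nonnegative.

Since $D$ divides $s$, the values of a step gate are multiples of $1/s$. The values of a level-$j$ flood gate are multiples of $1/(sq_j)$. By induction, every gate in a level-$j$ block, taken with its coefficient, has values that are multiples of $1/(s\prod_{i<j}q_i)$. Hence $F_A$ and $F_B$ are integer-valued.

Every gate is at most $A$, by (a). The coefficients of the gates in a level-$j$ block sum to $3\cdot2^j-2$. Thus $F\le Q((3T-2)A+3)\le QDA$.

Let $W=sA=D^{17d+24}$. A level-$0$ block has at most $2W$ nodes. Each further level multiplies the number of nodes by at most $q_j+2\le W$. So $|V|\le3W^{d+1}$. Also $Q\le W^{d+1}$, and hence $C\le W^{d+2}$. Since $d\ge2$, the number of items is
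$$2C|V|\ \le\ W^{2d+4}\ \le\ D^{29d\cdot4d}.\qquad∎$$

**Observation 4.4.** Each bidder can construct their valuation from their own map, so the valuations are independent. Moreover, $\min F_A=F_A(V)=0$ and $\min F_B=F_B(\emptyset)=0$, while $F_A(\emptyset)=Q$. By Lemma 2.6, $\mathsf{gft}=\min F$, and the endowment has welfare $2C|V|-Q$, which does not depend on the input.

### 4.3 The Lower Bound for Distribution $\mathcal D_d$

**Lemma 4.5.** *If $p_T$ is odd, then $\mathsf{gft}\ge Q$. If $p_T$ is even, then $\mathsf{gft}<4TQ/D$.*

*Proof.* Suppose that $p_T$ is odd. For any $S$, put $x=w(S\cap H_1(X))$ and $y=w(S\cap H_{p_T}(Y))$. Apply part 2 of Lemma 4.2 to $B$, and apply (c) to $f$ with $Z=\{\tau\}$. This gives
$$F(S)/Q\ \ge\ (1-x)+(x-y)+\big(y-\mathbf 1[\tau\in S]\big)+\mathbf 1[\tau\in S]\ =\ 1.$$

Suppose that $p_T$ is even. Take the set $S$ from part 1 of Lemma 4.2 for $\lambda=1$, and leave out $\tau$. The first and last terms of $F$ vanish, and $f(S)\le\delta$ by (b). Hence $F(S)/Q\le(4T-2)\delta$. ∎

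*Proof of Theorem 2.* The hypothesis on $m$ says that $\alpha\ge2^{d+10}$. Let $D$ be the largest power of two that is at most $\alpha^2$. Then
$$D>\alpha^2/2\ge2^{d+9}\alpha.$$
In particular $D\ge2^{d+10}$, so $\mathcal D_d$ is defined. By Claim 4.3, it uses at most $\alpha^{232d^2}\le m$ items. We add worthless items to reach exactly $m$.

We have $4T/D<1/\alpha$. By Lemma 4.5, an $\alpha$-approximation of the gains from trade is at least $Q/\alpha$ when $p_T$ is odd, and is less than $Q/\alpha$ when $p_T$ is even.

If the protocol outputs an allocation, the bidders announce their values in one more round, using $O(\log m)$ bits. By Observation 4.4, this reveals the gain over the endowment. In either version, we obtain a protocol for $\mathrm{PC}_{N,T}$ with at most $r+1\le T-2$ rounds.

By Corollary 2.4, the original protocol has cost
$$\Omega(2^b/2^d)-O(\log m)=2^{\Omega(b)},$$
where we used $b=D^d$ and $\log m\le240d^2\log D$. Finally, $b\ge\alpha^d=m^{1/(240d)}$. ∎

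The hypothesis of Theorem 2 holds for all $r\le2^{c(\log m)^{1/3}}$ when $c$ is a small constant and $m$ is large. In this range $m^{1/(240d)}\ge2^{\Omega((\log m)^{2/3})}$, so the communication bound is superpolynomial. This proves the Main Result.

**Corollary 4.6.** *With polynomial communication, each of the following tasks requires $2^{\Omega((\log m)^{1/3})}$ rounds:*

1. *for two matroid rank bidders, finding the optimal welfare, a Walrasian equilibrium, or an allocation with welfare at least $(1-\frac1{2m})\,\mathsf{sw}$;*
2. *finding the size of a largest common independent set of two matroids on $m$ elements, one held by each party;*
3. *finding the minimum of $F_A+F_B$, where each party holds one submodular function from $2^{[m]}$ to $\{0,\dots,m\}$.*

*Proof.* On $\mathcal D_d$, the optimal welfare determines the gains from trade. Welfare is an integer that is at most $m$, so the approximation in the first task is exact. Walrasian allocations are efficient as well.

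For the second task, a largest common independent set of Alice's matroid and the dual of Bob's has size $\mathsf{sw}-v_B(M)$. Bob can announce $v_B(M)$ in the first round.

The third task computes $\mathsf{gft}$ by Observation 4.4, and both $|V|$ and $C$ are at most $m$. ∎

## 5 Conclusion

Logarithmically many rounds suffice for approximate efficiency, but no polylogarithmic number of rounds suffices to clear a market. This already holds for two independent bidders with substitutable goods and $0/1$ marginal values. With large supplies, the number of rounds must be nearly linear in the number of goods.

The main open problem is the true round complexity for matroid rank bidders. We do not know whether it is polynomial in $m$. The exponent $1/3$ in our bound comes from three factors of $d$ in $\log m$: the depth of the recursion, the number of alphabet sizes, and the precision $\log(1/\delta)$ of each gate. Removing any one of them would improve the bound to $2^{\Omega(\sqrt{\log m})}$. In the other direction, it would be interesting to know whether, for every fixed $\varepsilon>0$, polylogarithmically many rounds can approximate the gains from trade within $m^\varepsilon$.

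## References

[1] N. Alon, N. Nisan, R. Raz, and O. Weinstein. Welfare maximization with limited interaction. *FOCS*, 2015.

[2] S. Assadi. Combinatorial auctions do need modest interaction. *EC*, 2017. arXiv:1705.01644.

[3] S. Assadi, Y. Chen, and S. Khanna. Polynomial pass lower bounds for graph streaming algorithms. *STOC*, 2019.

[4] M.-F. Balcan and N. J. A. Harvey. Submodular functions: Learnability, structure, and optimization. *SIAM Journal on Computing*, 2018.

[5] E. Balkanski and Y. Singer. A lower bound for parallel submodular minimization. *STOC*, 2020.

[6] J. Blikstad, S. Mukhopadhyay, D. Nanongkai, and T.-W. Tu. Fast algorithms via dynamic-oracle matroids. *STOC*, 2023.

[7] M. Braverman and R. Oshman. A rounds vs. communication tradeoff for multi-party set disjointness. *FOCS*, 2017.

[8] D. Chakrabarty, Y. Chen, and S. Khanna. A polynomial lower bound on the number of rounds for parallel submodular function minimization and matroid intersection. arXiv:2111.07474.

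[9] D. Chakrabarty, A. Graur, H. Jiang, and A. Sidford. Improved lower bounds for submodular function minimization. *FOCS*, 2022. arXiv:2207.04342.

[10] S. Dobzinski, N. Nisan, and S. Oren. Economic efficiency requires interaction. *STOC*, 2014.

[11] S. Dobzinski, S. Ron, and J. Vondrák. On the hardness of dominant strategy mechanism design. *STOC*, 2022.

[12] V. Guruswami and K. Onak. Superlinear lower bounds for multipass graph processing. arXiv:1212.6925.

[13] C.-C. Huang and Y. Kobayashi. Auction-based algorithms for matroid intersection: Near-linear query complexity and constant-pass semi-streaming. arXiv:2609.38685.

[14] H. Jiang. Minimizing convex functions with rational minimizers. arXiv:2007.01445.

[15] A. S. Kelso and V. P. Crawford. Job matching, coalition formation, and gross substitutes. *Econometrica*, 1982.

[16] X. Mao, G. Yang, and J. Zhang. Gadgetless lifting beats round elimination: Improved lower bounds for pointer chasing. arXiv:2411.10996.

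[17] N. Nisan and I. Segal. The communication requirements of efficient allocations and supporting prices. *Journal of Economic Theory*, 2006.

[18] N. Nisan and A. Wigderson. Rounds in communication complexity revisited. *SIAM Journal on Computing*, 1993.

[19] A. Schrijver. *Combinatorial Optimization: Polyhedra and Efficiency*. Springer, 2003.

[20] T. Terao. A faster auction algorithm for weighted matroid intersection. arXiv:2610.00920.

[21] A. Yehudayoff. Pointer chasing via triangular discrimination. *Combinatorics, Probability and Computing*, 2020.
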